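# The growth of Thompson's group $F$ and its random subgroups in the word metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the sphere of radius $n$ in Thompson's group $F$, with its standard generators, has size asymptotic to $C\big(\tfrac{3+\sqrt5}{2}\big)^n$. This determines the growth rate of $F$, as conjectured by Elder, Fusy and Rechnitzer. We also prove that the growth series is not rational. Finally, we show that two random elements in the word metric generate a subgroup of finite index with probability tending to one, and we compute the limiting probability of every isomorphism class of random $k$-generator subgroup.

## 1. Introduction

Let $S_n$ be the set of elements of $F$ of word length $n$ in the standard generators $x_0,x_1$, and let $G(t)=\sum |S_n|t^n$.

Cleary, Elder, Rechnitzer and Taback [7] studied random subgroups of $F$, measuring elements by the size of their tree diagrams. They described word length as perhaps the most natural measure, but could not use it because the sizes of the spheres were unknown. The best previous results are as follows.

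* **Growth rate.** Guba [14], improving on Burillo [4], proved $\lim|S_n|^{1/n}\ge(3+\sqrt5)/2=2.61803\ldots$. Elder, Fusy and Rechnitzer [8] computed 1500 terms, deduced the upper bound $2.62167\ldots$, and conjectured that Guba's bound is exact.
* **Growth series.** The series of the positive monoid is rational [4], while $F$ has no regular language of geodesics [6]. Whether $G$ is rational is asked in [1, Question 1.5.11]; see also [8].
* **Random subgroups.** In the tree-diagram models of [7], Golan Polak [13] proved that $k\ge2$ random elements generate $F$ with probability bounded away from zero. I know of no corresponding result for spheres in the word metric.

**Theorem A.** *Let $\gamma=(3+\sqrt5)/2$. There are $C>0$ and $0<\gamma_1<\gamma$ such that $|S_n|=C\gamma^n+O(\gamma_1^n)$.*

**Theorem B.** *The series $G(t)$ is not rational. It continues meromorphically along $[0,\sqrt2-1)$ and has a branch point at $\sqrt2-1$.*

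As in [2], we view $F$ as the group of increasing piecewise linear homeomorphisms $g$ of $\mathbb R$ with finitely many breakpoints, all dyadic, with slopes in $2^{\mathbb Z}$, and with
$$g(\xi)=\xi-\lambda(g)\ \text{ near }-\infty,\qquad g(\xi)=\xi-\rho(g)\ \text{ near }+\infty$$
for integers $\lambda(g),\rho(g)$. The map $\pi=(\lambda,\rho):F\to\mathbb Z^2$ is the abelianization [5]. We have $\pi(x_0)=(1,1)$ and $\pi(x_1)=(0,1)$, so $\rho(g)$ has the parity of the word length. For $m\ge1$ and $c\in(\mathbb Z/m)^\times$, put
$$F_{m,c}=\{g\in F:\lambda(g)\equiv c\rho(g)\pmod m\}.$$
By Bleak and Wassink [3], every finite-index subgroup of $F$ is isomorphic to one of these. Moreover, $F_{m,c}\cong F_{m',c'}$ exactly when $m=m'$ and $c'=c^{\pm1}$.

**Theorem C.** *Fix $k\ge2$. Let $g_i\in S_{n_i}$, $1\le i\le k$, be independent and uniform, where $n=\min n_i\to\infty$ and $\max n_i\le n^2$. Let $H=\langle g_1,\dots,g_k\rangle$.*

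1. *With probability tending to one, $H$ contains $[F,F]$ and has finite index in $F$.*
2. *If $k\ge3$, then*
$$\Pr(H\cong F_{m,c})\longrightarrow\frac{\zeta(k)}{\zeta(k-1)}\cdot\frac{|\{c,c^{-1}\}|}{m^k}.$$
*These limits sum to one over the isomorphism classes. In particular, $\Pr(H\cong F)\to\zeta(k)/\zeta(k-1)$.*
3. *If $k\ge3$ and some $n_i$ is odd, then $\Pr(H=F)\to\big((1-2^{-k})\zeta(k)\zeta(k-1)\big)^{-1}$.*
4. *If $k=2$, every isomorphism class has limiting probability zero.*

In [7], the *$k$-spectrum* is the set of isomorphism classes having positive asymptotic density among unordered $k$-tuples.

**Corollary D.** *Stratify $k$-tuples by either the maximum or the sum of their word lengths. The $2$-spectrum of $F$ is empty. For $k\ge3$, the $k$-spectrum consists exactly of the isomorphism classes of finite-index subgroups, with the densities in Theorem C(2).*

We read forest diagrams column by column, as in [8], and remove common carets by a weighted form of the substitution $z\mapsto z(1-z)$ of [7]. This gives a weighted walk in a quadrant. The key observation is that the relevant part of this walk has an explicit positive harmonic function at $t=1/\gamma$. No computer calculation is needed. We do not decide whether $G$ is algebraic or D-finite.

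Throughout,
$$q=t^2,\qquad s=1-q,\qquad t_0=1/\gamma=0.38196\ldots,\qquad t_*=\sqrt2-1.$$

## 2. Diagrams and weighted paths

### 2.1. The length formula

A *diagram* consists of two finite ordered forests of binary trees, top and bottom, on a common row of leaves. Each forest has one pointed tree. Extend both forests by trivial trees, and identify the trees of each forest with consecutive unit intervals, the pointed tree being $[0,1]$. Carets bisect intervals. The diagram represents the map sending each bottom leaf affinely to the corresponding top leaf.

A *common caret* is a pair of leaves that are siblings in both forests. A diagram without one is *reduced*. Each element has a unique minimal reduced diagram [2]. Its other reduced diagrams arise by *padding*, that is, by adding isolated unpointed leaves at the two ends.

A *gap* is the space between adjacent leaves. In each forest it has status $I$ if it lies inside a tree. Otherwise its status is $L$ or $R$, according as it lies left or right of the pointed tree. A leaf is *active* if it is a left child in at least one forest. The *cost* of a gap depends on its unordered pair of statuses and on the leaf immediately to its right. The last two columns below are used in §2.3.

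| Statuses | Cost, next leaf inactive | Cost, next leaf active | $\alpha$ | $\beta$ |
|---|---|---|---|---|
| $LR$ | 1 | 1 | $0$ | $st$ |
| $LL,\ RR,\ LI$ | 2 | 2 | $0$ | $sq$ |
| $RI$ | 1 | 3 | $st$ | $stq$ |
| $II$ | 2 | 4 | $sq$ | $sq^2$ |

**Length formula** (Belk–Brown [2, §4.2], after Fordham; in this form [8, Table 1]). *The word length of an element is the total cost of the gaps of its minimal reduced diagram.*

### 2.2. Blocks

A *cut* is a gap with top status $L$ and bottom status $R$. Call $g$ *forward* if its diagram has a cut. Inversion exchanges the forests, so $g$ and $g^{-1}$ cannot both be forward.

Splitting a forward diagram at all its cuts gives a *head*, a possibly empty sequence of *blocks*, and a *tail*. The head contains the bottom pointer and the tail contains the top pointer. The length of a piece is the cost of its gaps, with each cut charged to the piece on its right. The pieces can be chosen independently. Hence
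$$G=G_0+\frac{2UW}{1-B},\tag{1}$$
where $U,B,W$ count heads, blocks and tails by length, and $G_0$ counts the elements $g$ for which neither $g$ nor $g^{-1}$ is forward. All four series have nonnegative coefficients.

### 2.3. Paths

In a forest with $m$ leaves, let $a_n$ be the number of carets whose leftmost descendant leaf is leaf $n$. Write $i^-=\max(i-1,0)$, and define heights by
$$i_0=0,\qquad i_n=i_{n-1}^-+a_n.$$
This is the usual preorder encoding, in which $i_n$ counts the right subtrees still pending. It is a bijection onto the nonnegative sequences $(a_n)$ with $i_m=0$. Leaf $n$ is a left child exactly when $a_n>0$, and the gap after it lies inside a tree exactly when $i_n>0$.

Add a gap of cost 2 before the first leaf of a diagram and a gap of cost 0 after the last. Give each gap a *state* $(\mu\nu;i,j)$. Here $i,j$ are its top and bottom heights. The letter $\mu$ is $L$ if the gap lies left of the whole top pointed tree, and is $R$ otherwise. The letter $\nu$ is defined likewise for the bottom. Call $\mu\nu$ the *phase*, and write $o_{\mu\nu}=(\mu\nu;0,0)$. The state determines both statuses.

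Diagrams now correspond bijectively to paths from $o_{LL}$ to $o_{RR}$ with steps
$$(i,j)\longmapsto(i^-+a,\ j^-+b),\qquad a,b\ge0.$$
During a step, $\mu$ may change from $L$ to $R$ if $i=0$, and $\nu$ may change from $L$ to $R$ if $j=0$. Give the step the weight
$$\alpha\,\mathbf 1_{a=b=0}+\beta,$$
with $\alpha,\beta$ read from the table at its initial state. The weight of a path is the product of its step weights. Call $o_{LR}$ and $o_{RL}$ the *renewal states*.

**Lemma 1.** *As formal power series, the following families of paths have the stated total weights.*

* *From $o_{LL}$ to $o_{RR}$: $qG/s^2$.*
* *From $o_{LL}$ to $o_{RR}$, avoiding the renewal states: $qG_0/s^2$.*
* *From $o_{LL}$ until the first visit to $o_{LR}$: $qU/s$.*
* *From $o_{LR}$ until the first return: $B$.*
* *From $o_{LR}$ to $o_{RR}$, with no return to $o_{LR}$: $W/s$.*

*Proof.* Distinct common carets are disjoint. Apply inclusion–exclusion by marking any set of them, each with sign $-1$. Collapsing the marked carets gives an arbitrary diagram with an arbitrary set of marked leaves.

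Expanding a marked leaf creates one $II$ gap of cost 2, and makes the preceding gap be followed by an active leaf. No other cost changes. Thus a gap of cost $c$, whose cost before an active leaf is $c_1$, contributes $t^c-qt^{c_1}$. This is the stated step weight.

Collapsing preserves visits to renewal states, so the argument applies to each family. The added initial gap contributes $q$, and padding contributes $1/s$ at each padded end. ∎

As a check, expanding the first path sum gives $G=1+4t+12t^2+36t^3+108t^4+314t^5+\cdots$, in agreement with [8].

## 3. Proof of Theorem A

Let $K$ be the matrix of step weights, acting by $Kf(\sigma)=\sum_{\sigma'}K(\sigma,\sigma')f(\sigma')$. Let $K_{\mu\nu}$ be its restriction to one phase. It is a polynomial in $t$ whose coefficients are bounded operators on the Banach space
$$\mathcal B=\{f:\ \sup 2^{i+j}|f(\mu\nu;i,j)|<\infty\}.$$

### 3.1. A Lyapunov function

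Put $V(\sigma)=c(\sigma)2^{-i-j}$, where $c=0$ at the renewal states, $c=5/4$ at states with statuses $RI$, and $c=1$ elsewhere.

**Lemma 2.** *For $0\le t\le t_0$, we have $K_{\mu\nu}V\le0.997\,V$ at every nonrenewal state.*

*Proof.* Within any one phase,
$$\sum_{a,b\ge0}V(i+a,j+b)\le\tfrac92\,2^{-i-j}.$$
For the sum arising from an $LI$ state, $9/2$ can be replaced by $4$. Indeed, the quadrant being summed then contains $RI$ states only if it is all of phase $LR$ or $RL$. In that case the sum is $4+\frac14-1$.

On $[0,t_0]$ we have $q<0.1459$, $sq<0.12462$ and $st<0.32624$. This gives the following bounds for $K_{\mu\nu}V/V$.

| Statuses | Bound |
|---|---|
| $LL,\ RR$ | $\frac92sq<0.561$ |
| $LI$ | $8sq<0.997$ |
| $RI$ | $2st(1+\frac{18}5q)<0.996$ |
| $II$ | $4sq(\frac54+\frac92q)<0.951$ |

These cover all nonrenewal states. ∎

Let $K'$ be $K$ with the renewal states deleted. It is block triangular in the phases, so Lemma 2 shows that its spectral radius on $\mathcal B$ is less than one. Hence $(1-K')^{-1}$ is holomorphic near $[0,t_0]$. By Lemma 1, so are $G_0,U,B,W$. Pringsheim's theorem for series with nonnegative coefficients now gives:
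$$G_0,\ U,\ B,\ W\ \text{ have radii of convergence greater than }t_0.\tag{2}$$

### 3.2. A harmonic function

Write
$$\Pi(x,y)=\frac1{(1-x)(1-y)},\qquad \Phi(x,y)=\frac{sq(1+q\Pi(x,y))}{xy}.$$
Let $e(i,j)=x^iy^j$ with $0<x,y<1$. Summing geometric series gives
$$\frac{K_{LR}e}{e}=\begin{cases}\Phi&i,j>0,\\ sq\Pi/y&i=0<j,\\ (y/t)\Phi&j=0<i,\\ st\Pi&i=j=0.\end{cases}$$
Suppose $z\in(0,1)$ satisfies
$$(z-q)(1-z)=q,\tag{3}$$
and define
$$x_z=q+sq/z,\qquad \psi_z(i,j)=x_z^{\,i}z^j.$$
Since $1-x_z=s(z-q)/z$, we have $sq\Pi(x_z,z)=z$, and therefore $\Phi(x_z,z)=1$. Consequently
$$K_{LR}\psi_z=\psi_z\quad(j>0),\qquad K_{LR}\psi_z=\frac zt\,\psi_z\quad(j=0).\tag{4}$$
The first identity also holds for $K_{LL}$.

The value $z=t$ satisfies (3) exactly when $(1-t)^2=t$, that is, when $t=t_0$. So at $t_0$ the function $\psi_{t_0}$ is harmonic for $K_{LR}$ everywhere. Since $t_0<1/2$ and $x_{t_0}=0.472\ldots<1/2$, we have $\psi_{t_0}\le V$ away from the origin.

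Iterate the harmonic equation $N$ times from $o_{LR}$, stopping each path at its first return. By Lemma 2, the paths that have not returned contribute $O(0.997^N)$. Letting $N\to\infty$ gives
$$B(t_0)=1.\tag{5}$$

The one-leaf block has length 1. Since $B$ has nonnegative coefficients, $t_0$ is therefore the only zero of $1-B$ in $|t|\le t_0$, and it is simple. By (1) and (2), $G$ is meromorphic in a larger disc with this single pole. Theorem A follows, with
$$C=\frac{2U(t_0)W(t_0)}{t_0B'(t_0)}>0.\qquad∎$$

## 4. Proof of Theorem B

We continue $G$ from $t_0$ to $t_*$, around $t_*$, and back to $t_0$. We then show that the pole has disappeared. Two standard results are used.

* **Toeplitz index theorem** [9]. Suppose $a(y)=\sum a_ny^n$ converges absolutely and has no zero on $|y|=r$. Then $f\mapsto\big(\sum_{j'\ge1}a_{j'-j}f(j')\big)_{j\ge1}$ is Fredholm on the sequences that are $o(r^j)$. Its index is the winding number of $a$ on that circle.
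* **Analytic Fredholm theorem** [10, Chapter XI]. A holomorphic family of Fredholm operators on a disc, invertible at one point, has a meromorphic inverse.

### 4.1. Excursions in a half-plane

Fix $0<t\le t_*$. The roots $y_-\le y_+$ of (3) lie in $(0,1)$, have sum $1+q$ and product $2q$, and coincide exactly at $t_*$. These relations give
$$x_{y_\pm}=y_\mp-\tfrac12y_\mp^2<\tfrac12,\qquad y_+<s.$$
Also $y_-<2/3<s$. For $y=y_\pm$, the equation $\Phi(x,y)=1$ is quadratic in $x$, with roots $x_y$ and $s$, and $\Phi<1$ between them. We may therefore choose radii with
$$0<r<y_-,\qquad \max(y_+,2/3)<\bar r<s,\qquad \Phi(\bar r,r)=\Phi(r,\bar r)<1.\tag{6}$$

Consider the steps $(i,j)\mapsto(i-1+a,j-1+b)$ on all of $\mathbb Z^2$, with the $II$ weights. If $\Phi(x,y)\le1$, then $e=x^iy^j$ is superharmonic for these steps. Thus, for paths stopped on first entering any given set,
$$\sum_{\text{paths}}\text{weight}\cdot e(\text{end})\le e(\text{start}).\tag{7}$$

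Let $X(y)$ count such paths from $(1,0)$ until they first reach $i=0$, with $y$ marking the final value of $j$. By (6) and (7), this Laurent series converges absolutely on $r\le|y|\le\bar r$, and $|X|<1$ there. Decomposing after the first step gives $\Phi(X(y),y)=1$. By (7), $X(y)\le x$ for positive $x,y$ with $\Phi(x,y)\le1$. Hence $X(y_\pm)=x_{y_\pm}$.

An *excursion* starts on $i=0$ with a step $(0,j)\mapsto(a,j-1+b)$, of $LI$ or $RI$ weight, and continues with $II$ steps until $i=0$. Counted by their displacement in $j$, the two kinds of excursion have generating functions
$$\tau_L(y)=\frac{sq\,\Pi(X(y),y)}y,\qquad \tau_R(y)=\frac{X(y)}t.$$
Both have nonnegative coefficients and are strictly convex on $[r,\bar r]$.

**Lemma 3.** *In the annulus $r\le|y|\le\bar r$, the zeros of $1-\tau_L$ are $y_\pm$. The function $1-\tau_R$ has a zero $w\in[y_-,2/3)$ depending analytically on $t$. Any other zero of it is real and exceeds $2/3$.*

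*Proof.* We have already seen that $\tau_L(y_\pm)=1$. Conversely, $\tau_L(y)=1$ and $\Phi(X,y)=1$ imply $X=q+sq/y$, and then (3).

If $\tau_R(y)=1$, then $\Phi(t,y)=1$, which reads
$$(y-st)(1-y)=t^3(1+t).\tag{8}$$
At $y=2/3$ the left side exceeds $0.107$ and the right side is below $0.101$. So (8) has real roots $w<2/3<w'$. Also $\Phi(t,2/3)<1$, which gives $\tau_R(2/3)<1$.

At $y=t+t^2$ we have $(y-q)(1-y)-q=t(1-2t-t^2)\ge0$. Hence $y_-\le t+t^2$, which is equivalent to $x_{y_-}\ge t$. Thus $\tau_R(y_-)\ge1$, and $\tau_R=1$ somewhere in $[y_-,2/3)$. That point must be $w$. ∎

At $t=t_0$ we have $y_-=t_0$, $y_+=2t_0$ and $w=x_{t_0}=0.472\ldots$.

### 4.2. The walk on the boundary

Call a state with $ij=0$ a *boundary state*. For boundary states $\sigma,\sigma'$, let $P(\sigma,\sigma')$ be the total weight of nonempty paths from $\sigma$ to $\sigma'$ with no intermediate boundary state.

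If a boundary function $f$ is $O(2^{-i-j})$, then
$$P^nf\to0\quad\text{pointwise}\tag{9}$$
in each of the following cases:

* $t<t_0$;
* $t=t_0$, and $P$ is restricted to one phase with its renewal state, if any, deleted.

Indeed, extend $f$ by zero. Then $\sum P^n|f|\le\sum K^n|f|$, with the same restriction on $K$. The latter sum is finite by Lemma 2, together with $B(t)<1$ in the first case.

From now on, consider only functions invariant under exchanging top and bottom. They are determined by their values at the origins and on the four rays $\mathcal R_{\mu\nu}=\{(\mu\nu;0,j):j\ge1\}$. Let $\mathcal X_r$ be the space of such functions that are $o(r^{i+j})$, with the weighted supremum norm.

Let $T_L,T_R$ be the Toeplitz operators with symbols $\tau_L,\tau_R$. Writing $f_{\mu\nu}$ for the restriction of $f$ to $\mathcal R_{\mu\nu}$, define
$$(Tf)_{R\nu}=T_Rf_{R\nu},\qquad (Tf)_{L\nu}=T_L(f_{L\nu}+f_{R\nu}),$$
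and let $Tf$ vanish at the origins.

**Lemma 4.** *The operator $P-T$ is bounded from $\mathcal X_{\bar r}$ to $\mathcal X_r$.*

*Proof.* Start at $(0,j)$ with $j\ge1$. Excursions whose second coordinate stays positive contribute equally to $P$ and $T$. Every other contributing path reaches a first point of the form $(i,0)$, because each step lowers the second coordinate by at most one.

Apply (7) after the first step, with $(x,y)=(\bar r,r)$. The sum of $\text{weight}\cdot\bar r^{\,i}$ over these initial portions is $O(r^j)$. This bounds the remaining contribution to $P$.

In $T$, the excursion continues from $(i,0)$ to some $(0,j')$. By (7) with $(x,y)=(r,\bar r)$, the sum of $\text{weight}\cdot\bar r^{\,j'}$ over continuations is at most $r^i\le\bar r^{\,i}$. So this contribution is also $O(r^j)$.

The rows at the origins are bounded by the same two applications of (7). Since (6) is strict, we may decrease $r$ slightly in these estimates, turning $O$ into $o$. ∎

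The estimates hold with absolute values for complex $t$ near the chosen real value, so these operators depend holomorphically on $t$.

The inclusion $\mathcal X_r\subset\mathcal X_{\bar r}$ is compact, and $T$ is block triangular. By Lemmas 3 and 4 and the Toeplitz index theorem, $1-P$ is Fredholm on $\mathcal X_r$.

Its index is $-4$. At $t_0$, convexity gives $|\tau_L|,|\tau_R|<1$ on $|y|=1/2$. Each of $1-\tau_L$ and $1-\tau_R$ has exactly one zero, which is simple, in $r<|y|<1/2$. So each has winding number $-1$ on $|y|=r$. By Lemma 3 and continuity, these winding numbers do not depend on $t$ or on the choice (6).

### 4.3. Analytic continuation

Use the root $z$ of (3) as the parameter:
$$t(z)^2=\frac{z(1-z)}{2-z}.$$
As $z$ runs from $t_0$ to $2t_0$, the value $t(z)$ rises from $t_0$ to $t_*$ and returns to $t_0$. We have $z=y_-$ on the first part and $z=y_+$ on the second.

Consider functions of the form
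$$f_{L\nu}(j)=f^0_{L\nu}(j)+c_\nu z^j+c'_\nu w^j,\qquad f_{R\nu}(j)=f^0_{R\nu}(j)+c''_\nu w^j,\tag{10}$$
where $f^0\in\mathcal X_r$ and $f=f^0$ at the origins. For either symbol $\tau=\sum\tau_ny^n$ and $r<|u|<\bar r$,
$$\sum_{j'\ge1}\tau_{j'-j}u^{j'}=\tau(u)u^j-\sum_{j'\le0}\tau_{j'-j}u^{j'},$$
and the last sum is $o(r^j)$. We have $\tau_L(z)=\tau_R(w)=1$, also for nearby complex $z$ by the identity theorem. Together with Lemma 4, this expresses $(1-P)f$ as an element of $\mathcal X_r$ plus the terms
$$\big((1-\tau_L(w))c'_\nu-\tau_L(w)c''_\nu\big)w^j\quad\text{on }\mathcal R_{L\nu}.\tag{11}$$
Treating the coefficients in (10) and (11) as separate coordinates defines a locally holomorphic family
$$\mathcal A(z):\mathcal X_r\oplus\mathbb C^6\longrightarrow\mathcal X_r\oplus\mathbb C^2.$$
It is Fredholm of index $-4+6-2=0$.

For real $z$, its invertibility does not depend on the choice (6). To see this, compare two choices $r<r'$. Injectivity passes from the larger space to the smaller. Surjectivity on the smaller gives dense range on the larger. Both indices are zero, so the two operators are invertible together, and their inverses are then compatible.

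Take $z$ slightly below $t_0$. Then $t(z)<t_0$ and $r<z<w<1/2$. The representation (10) is unique, and every such function satisfies (9). So $\mathcal A(z)$ is injective, hence invertible. If $\delta$ is the indicator of $o_{RR}$, then $\mathcal A(z)^{-1}(\delta,0)$ represents $\sum P^n\delta$. By Lemma 1, the function
$$\Gamma(z)=\frac{s^2}{q}\big(\mathcal A(z)^{-1}(\delta,0)\big)(o_{LL})$$
equals $G(t(z))$ for these $z$. Applying the analytic Fredholm theorem along a finite chain of discs continues $\Gamma$ meromorphically to a neighbourhood of $[t_0,2t_0]$.

### 4.4. The pole disappears

**Lemma 5.** *The operator $\mathcal A(2t_0)$ is invertible.*

*Proof.* Here $t=t_0$ and $z=2t_0$, and the representation (10) is again unique. Since the index is zero, it suffices to show that a real kernel element $f$ vanishes. We have $f=Pf$, and the coefficients (11) are zero.

*Phase $RR$.* Here $f=O(2^{-i-j})$, so $f=0$ by (9). Hence $c''_R=0$. Since $\tau_L(w)\ne1$, also $c'_R=0$.

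*Phases $LR$ and $RL$.* The identities (4) hold with $P$ in place of $K$, for both $\psi_{y_-}$ and $\psi_{y_+}$. To see this, iterate harmonicity until the boundary is reached. The remainder tends to zero because $\psi_{y_\pm}\le2^{-i}y_\pm^j$ and $\Phi(1/2,y_\pm)<1$.

Put $c=c_R$ and $o=o_{LR}$. Changing the sign of $f$ if necessary, assume $c\ge0$. In phase $LR$, set
$$g=f-c\psi_z-(f(o)-c)\psi_{t_0}.$$
Then $g(o)=0$ and $g=O(2^{-i-j})$. Since $z/t=2$, equation (4) gives
$$g-Pg=c\,\psi_z\mathbf 1_{j=0}.$$
Iterating away from $o$ and using (9) shows $g\ge0$. At $o$ the equation reads $0=Pg(o)+c$. Thus $c=0$, and then $g=0$ by (9).

It follows that $f_{LR}(j)=f(o)t_0^j$. This must be $o(r^j)$ with $r<t_0$, so $f(o)=0$. Therefore $f$ vanishes in phase $LR$, and by symmetry in phase $RL$. Hence $c''_L=c'_L=0$.

*Phase $LL$.* Now $f_{LL}(j)=c_Lz^j+o(r^j)$. If $c_L=0$, then (9) finishes the proof. Otherwise normalize $c_L=1$. Put $x=x_z$ and
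$$\Psi(i,j)=\max\{\psi_z(i,j),\psi_z(j,i)\}=x^{\min(i,j)}z^{\max(i,j)}.$$
By (4) and symmetry, $K_{LL}\Psi\ge\Psi$ away from the origin. At the origin, using $sq=z(1-x)(1-z)$,
$$K_{LL}\Psi(0,0)=sq\sum_{i,j}\Psi(i,j)=\frac{z(1-x)(1+z)}{1-xz}>1.$$
The inequality is equivalent to $z+z^2(1-x)>1$, which holds because $z>0.76$ and $x<1/2$. Iterating to the boundary as above gives $P\Psi\ge\Psi$, strictly at the origin.

The function $g=f-\Psi$ is $o(r^{i+j})$ on the boundary and satisfies $g-Pg=P\Psi-\Psi$. By (9), $g=\sum P^n(P\Psi-\Psi)$. Every state of this phase leads to its origin, so $g>0$. Also $g\ge Pg$.

Choose $y\in(r,t_0)$. By convexity, $\tau_L(y)>1>\tau_L(1/2)$. Keep finitely many excursions, enough that their generating polynomial $\tilde\tau$ satisfies $\tilde\tau(y)>1$. For some $N$, these excursions keep a positive second coordinate whenever they start at $j>N$.

Choose $\varepsilon>0$ so that $d(j)=\max\{\varepsilon y^j-g(0,j),0\}$ vanishes for $1\le j\le N$. For $j>N$ we then have $d(j)\le\sum_n\tilde\tau_n\,d(j+n)$. Hence
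$$\sup_j2^jd(j)\le\tilde\tau(1/2)\,\sup_j2^jd(j).$$
The supremum is finite and $\tilde\tau(1/2)<1$, so $d=0$. Thus $g(0,j)\ge\varepsilon y^j$, contradicting $g(0,j)=o(r^j)$. ∎

The function $\Gamma(y_-(t))$ continues $G$ meromorphically up to $t_*$, and near $t_*$ it is meromorphic in $\sqrt{t_*-t}$. Suppose it were meromorphic in $t$ there. Then $\Gamma(z)=G(t(z))$ along all of $[t_0,2t_0]$. By Theorem A, $\Gamma$ would have a pole at $2t_0$, contradicting Lemma 5. So $t_*$ is a branch point, and Theorem B is proved. ∎

## 5. Random subgroups

### 5.1. A random element

A cut of a forward element $g$ corresponds to integers $a\ge1$ and $b\le0$ with $g(a)=b$. Crossing a block with $u$ top trees and $v$ bottom trees increases $(a,b)$ by $(v,u)$. It follows that $\pi(g)$ is the sum of the vectors $(u,v)$ of its blocks, plus a vector determined by its head and tail.

We use five particular blocks. Leaves not covered by a listed tree are trivial trees in that forest.

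| Block | Description | Length | $(u,v)$ |
|---|---|---|---|
| $\mathsf e$ | one leaf | 1 | $(1,1)$ |
| $\mathsf c$ | one bottom caret | 3 | $(2,1)$ |
| $\mathsf b_0$ | top right comb on three leaves | 5 | $(1,3)$ |
| $\mathsf b_1$ | bottom caret on leaves 1, 2; top left comb on leaves 2, 3, 4 | 5 | $(2,3)$ |
| $\mathsf b_2$ | top left comb on five leaves | 5 | $(1,5)$ |

Put $\varepsilon_m=1/m+n^{-1/2}$.

**Lemma 6.** *Let $g$ be uniform in $S_n$, with $n\to\infty$.*

1. *With probability tending to one, $g$ or $g^{-1}$ is forward. The number of leaves in its head and tail is bounded in probability.*
2. *With probability tending to one, its block sequence contains any prescribed finite word of consecutive blocks.*
3. *The vector $(\lambda,\lfloor\rho/2\rfloor)$ becomes equidistributed modulo each fixed integer.*
4. *After conditioning on an event of probability $1-o(1)$, the following bounds hold uniformly. Each of the events $m\mid\lambda$ and $m\mid\rho$ has probability $O(\varepsilon_m)$. The vector $\pi(g)$ lies on a given line modulo a prime $p$ with probability $O(\varepsilon_p)$, and on a given real affine line with probability $O(n^{-1/2})$.*

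*Proof.* By (5), giving each block of length $\ell$ probability $t_0^\ell$ defines a probability distribution. By (2), it has exponential tails. For independent blocks with this law, the probability that some partial sum of lengths equals $N$ is
$$t_0^N[t^N](1-B)^{-1}.$$
This is positive and, by §3, has a positive limit. So it is bounded away from zero.

By (1) and Theorem A, the head and tail have total length $\ell$ with probability $O(t_0^\ell[t^\ell]UW)$, uniformly in $n$. Together with (2), this proves part 1.

Given a head and tail of total length $\ell\le n/2$, the blocks are distributed as independent blocks conditioned to reach total length exactly $n-\ell$. The conditioning event has probability bounded below. The law of large numbers, applied to the first $\lfloor\kappa n\rfloor$ blocks for small $\kappa>0$, therefore proves part 2. It also shows that, with probability $1-o(1)$, the number $N$ of blocks from $\{\mathsf b_0,\mathsf b_1,\mathsf b_2\}$ is at least a fixed positive multiple of $n$. This is the event in part 4.

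Condition on everything except the choices among these three blocks at their $N$ positions. As they have equal lengths, the choices are independent and uniform. Thus
$$\pi(g)=\text{constant}\pm(N_1,2N_2),$$
where $N_i$ counts $\mathsf b_i$. The pair $(N_1,N_2)$ is a random walk with steps $(0,0),(1,0),(0,1)$, which proves part 3.

Given $N_2$, the variable $N_1$ is binomial with parameters $N-N_2$ and $1/2$. Outside an exponentially unlikely event, $N-N_2\ge N/2$. This binomial law is unimodal with atoms $O(n^{-1/2})$, so every residue class modulo $m$ has mass $O(\varepsilon_m)$. The same holds with $N_1,N_2$ exchanged. Each condition in part 4 restricts one of these variables given the other, apart from the trivial case of modulus at most 2. The bounds follow. ∎

### 5.2. A generation criterion

We use the following theorem of Golan Polak [12, Theorems 1.1 and 1.3]. A subgroup $H\le F$ contains $[F,F]$ if and only if both of these conditions hold:

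* every element of $[F,F]$ agrees with elements of $H$ on the pieces of some finite dyadic subdivision;
* some element of $H$ fixes an interior dyadic point, with left slope 1 and right slope 2.

Both conditions are preserved by the standard conjugacy between the interval and line models [2, §3.1].

**Lemma 7.** *Let $f,g$ be forward elements whose heads and tails each have at most $A$ leaves. Let $D$ be a positive common multiple of $\gcd(\lambda(f),\lambda(g))$ and $\gcd(\rho(f),\rho(g))$. If both block sequences contain*
$$\mathsf e^A\big((\mathsf{eec})^D\mathsf e\big)^D\mathsf e^A,$$
*then $H=\langle f,g\rangle$ contains $[F,F]$.*

*Proof.* For $h\in\{f,g\}$, the bounds on the head and tail give
$$h(\xi)=\xi-\lambda(h)\quad(\xi\le-A),\qquad h^{-1}(\xi)=\xi+\rho(h)\quad(\xi\ge A).$$
The two factors $\mathsf e^A$ give $h(A)\le-A$. Hence $\lambda(h),\rho(h)>0$, and $h(\xi)<\xi$ for all $\xi$.

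Suppose $J$ and $J+m$ are compact intervals in $(-\infty,-A]$, with $D\mid m$. Write $m$ as a difference of two nonnegative integer combinations of $\lambda(f)$ and $\lambda(g)$. Then two positive words in $f,g$ translate $J$ and $J+m$ onto the same interval. So an element of $H$ translates $J$ onto $J+m$. Using inverses, the same holds in $[A,\infty)$.

An occurrence of $\mathsf{eec}$ in $f$ starts at a cut $(a,b)$. There $f$ maps $[a,a+2]$ to $[b,b+2]$ with slope 1, and $[a+2,a+3]$ to $[b+2,b+4]$ with slope 2. For the displayed occurrences, these domains lie in $[A,\infty)$ and these images lie in $(-\infty,-A]$. Their starting cuts realize every residue pair modulo $D$, because $(3,4)$ and $(1,1)$ generate $\mathbb Z^2$.

Call two intervals equivalent if an element of $H$ maps one affinely onto the other. The translations and the slope-1 pieces show that all integer unit intervals in the two half-lines are equivalent. The slope-2 piece shows that their halves belong to the same class. By induction, all standard dyadic intervals of length at most 1 in $[A,\infty)$ are equivalent.

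The first condition of the criterion therefore holds for elements compactly supported in $[A,\infty)$. Every element of $[F,F]$ is conjugate to such an element by a power of $f$, so the condition holds in general.

For the second condition, choose occurrences with $(a',b')\equiv(a+1,b+1)\pmod D$. Compose
$$a+2\overset{f}{\longmapsto}b+2\longmapsto b'+1\overset{f^{-1}}{\longmapsto}a'+1\longmapsto a+2,$$
where the unlabelled arrows are local translations realized in $H$. The composite has left slope 1 and right slope 2. ∎

### 5.3. Proof of Theorem C

Write $v_i=(\lambda_i,\rho_i)=\pi(g_i)$, and put $\Lambda=\pi(H)$ and $\Delta=\det(v_1,v_2)$. Condition each $g_i$ as in Lemma 6(4). This preserves independence and changes probabilities by $o(1)$. The bound for real lines gives, for every fixed $M$,
$$\Pr(\lambda_1\rho_1=0)\to0,\qquad\Pr(|\Delta|\le M)\to0.\tag{12}$$

We need a simple sieve estimate, in the style of Ekedahl and Poonen [15]. Suppose an integer random variable $Z$ satisfies $|Z|\le2n^4$, and $\Pr(m\mid Z)=O(\varepsilon_m)$ for $m$ in a set $\mathcal M$. Then
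$$\sum_{m\in\mathcal M,\ m>M}\Pr(Z\ne0,\ m\mid Z)\,\varepsilon_m=O(1/M)+o(1).\tag{13}$$
Indeed, each term with $m\le\sqrt n$ is $O(m^{-2})$. For the other terms, $\varepsilon_m\le2n^{-1/2}$, and a nonzero $Z$ has only $n^{o(1)}$ divisors.

**Parts 1 and 4.** Apply (13) to $\lambda_1$ and $\rho_1$. By independence, $\gcd(\lambda_1,\lambda_2)$ and $\gcd(\rho_1,\rho_2)$ are bounded in probability. Take $A$ and $M$ large, put $D=M!$, and invert $g_1,g_2$ if necessary. Lemmas 6 and 7 show that $H\supset[F,F]$ with limiting probability arbitrarily close to one. Together with (12), this proves part 1.

Suppose $\Lambda$ has finite index. Divide its two coordinates by $\gcd(\lambda_i)$ and $\gcd(\rho_i)$, respectively. The resulting lattice projects onto both factors of $\mathbb Z^2$. It therefore equals $\{(u,v):u\equiv cv\pmod m\}$ for a unique $m\ge1$ and $c\in(\mathbb Z/m)^\times$. Call $(m,c)$ the *type* of $\Lambda$. By [3, Theorem 1.8], $\pi^{-1}(\Lambda)\cong F_{m,c}$.

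For $k=2$,
$$m=\frac{|\Delta|}{\gcd(\lambda_1,\lambda_2)\gcd(\rho_1,\rho_2)}\longrightarrow\infty$$
in probability. Since $m$ is an isomorphism invariant, part 4 follows.

**Parts 2 and 3.** Let $k\ge3$. For primes $p$ we have $\Pr(p\mid\Delta)=O(\varepsilon_p)$, since this event requires either $p\mid\lambda_1$ or that $v_2$ lie on a line determined by $v_1$.

Suppose $\Delta\ne0$ and $\gcd(\lambda_1,\lambda_2)\le M$. If a prime $p>M$ divides $[\mathbb Z^2:\Lambda]$, then $p\mid\Delta$, and $v_1,v_2$ span a line modulo $p$ that contains $v_3$. So (13) gives
$$\Pr\big(\text{some prime }p>M\text{ divides }[\mathbb Z^2:\Lambda]\big)=O(1/M)+o(1).\tag{14}$$

Pass to a subsequence on which the parities of the $n_i$ are fixed. By Lemma 6(3), the rows $(\lambda_i)$ and $(\rho_i)$ converge in law over the profinite integers $\widehat{\mathbb Z}$. The limiting rows are independent and Haar distributed on $\widehat{\mathbb Z}^k$ and $(n_i)+2\widehat{\mathbb Z}^k$, respectively.

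The limiting matrix almost surely has rank two over each $\mathbb Z_p$, and rank two modulo all but finitely many $p$. Its $p$-adic column spans therefore determine a finite-index lattice in $\mathbb Z^2$. The column span is locally constant on matrices of rank two over $\mathbb Z_p$. Combining this with (14), $\Lambda$ converges in total variation to that random lattice.

The limiting matrix has rank two modulo an odd prime $p$ with probability $(1-p^{-k})(1-p^{1-k})$. If some $n_i$ is odd, the probability at $p=2$ is $1-2^{1-k}$. Multiplying these independent probabilities proves part 3.

Finally, divide the limiting rows by their greatest common divisors, obtaining primitive vectors $\lambda',\rho'$. By $\mathrm{GL}_k(\widehat{\mathbb Z})$-invariance, $\lambda'$ is uniform among primitive vectors, independently of $\rho'$. The type is $(m,c)$ exactly when $\lambda'\equiv c\rho'\pmod m$ and the vectors are not proportional modulo $mp$ for any prime $p$.

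For $p\nmid m$, the local probability is
$$1-\frac{p-1}{p^k-1}=\frac{1-p^{1-k}}{1-p^{-k}}.$$
Now suppose $p^e$ exactly divides $m$, with $e\ge1$. The congruence modulo $p^e$ has probability $p^{-ek}/(1-p^{-k})$. Exactly $p$ of its $p^k$ lifts modulo $p^{e+1}$ are proportional to $\rho'$. The local probability is therefore $p^{-ek}$ times the factor above. Hence
$$\Pr\big(\text{type }(m,c)\big)\longrightarrow m^{-k}\prod_p\frac{1-p^{1-k}}{1-p^{-k}}=\frac{\zeta(k)}{\zeta(k-1)\,m^k}.$$
This limit does not depend on the parities. Identifying $c$ with $c^{-1}$ proves part 2. The total mass is one because $\sum_m\varphi(m)m^{-k}=\zeta(k-1)/\zeta(k)$. ∎

### 5.4. Proof of Corollary D

Choose a uniform ordered $k$-tuple of size $N$. Given their lengths, its entries are independent and uniform in their spheres.

For the maximum stratification, Theorem A shows that all lengths exceed $N/2$ with probability tending to one. For the sum stratification, Theorem A shows that the law of the lengths is within constant factors of the uniform law on compositions of $N$. So all lengths exceed $\sqrt N$ with probability tending to one.

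In both cases, Theorem C applies after conditioning on the lengths. Tuples with repeated entries are negligible, so unordered tuples have the same limiting densities. ∎
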